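# Bounding the asymmetry of Outer space and the inverse of an automorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F_n$ be a free group of rank $n\ge 2$, and let $d$ be the Lipschitz metric on its Outer space. We prove that $d(Y,X)\le (3n-4)\,d(X,Y)+\log V(Y)-\log V(X)$ for an explicit $\operatorname{Out}F_n$-invariant function $V$. The constant $3n-4$, which is the dimension of the space, cannot be lowered for any function in place of $\log V$. It follows that if an automorphism stretches cyclic words by a factor of at most $\Lambda$, then its inverse stretches them by at most $\Lambda^{3n-4}$. The same inequality holds for growth rates. For $n\ge3$ we construct fully irreducible automorphisms showing that the exponent must be at least $2n-2$, twice the exponent for integer matrices.

## 1. Introduction

Let $F_n$ be the free group on $x_1,\dots,x_n$, where $n\ge2$. We write $|w|$ for the length of a reduced word $w$. Nontrivial conjugacy classes are identified with *cyclic words*, and $|\gamma|$ denotes the length of a cyclic word $\gamma$. For $\Phi\in\operatorname{Aut}F_n$ put $\|\Phi\|=\sum_i|\Phi(x_i)|$. For $\phi\in\operatorname{Out}F_n$, let $\|\phi\|$ be the least norm of a representative, and put
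$$\Lambda(\phi)=\sup_\gamma\frac{|\phi(\gamma)|}{|\gamma|},\qquad \lambda(\phi)=\lim_{k\to\infty}\Lambda(\phi^k)^{1/k}.$$
We call $\phi$ *fully irreducible* if no positive power of it preserves the conjugacy class of a nontrivial proper free factor. In that case $\lambda(\phi)$ is the usual stretch factor.

Whitehead's algorithm [18] decides whether an automorphism carries one tuple of words to another. Myasnikov–Shpilrain [17] and Lee [15] studied its cost by counting the shortest words in an automorphic orbit. We study a second source of cost, the size of the automorphism to be found. In the most basic instance the first tuple is a basis and the second is $(x_1,\dots,x_n)$, so that the task is to invert an automorphism. Put
$$\alpha_n(N)=\max_{\|\Phi\|\le N}\|\Phi^{-1}\|,\qquad \beta_n(N)=\max_{\|\phi\|\le N}\|\phi^{-1}\|.$$
Ladra–Silva–Ventura [14] posed the following.

**Problem.** *How fast do $\alpha_n$ and $\beta_n$ grow for $n\ge3$? Is $\alpha_n$ bounded by a polynomial?*

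For $\operatorname{GL}_n(\mathbb Z)$, Cramer's rule gives the exponent $n-1$. For free groups, Handel–Mosher [11] proved that $\log\lambda(\phi^{-1})/\log\lambda(\phi)$ is bounded in terms of $n$. Dowdall–Kapovich–Leininger [6] showed that the bound must tend to infinity with $n$. Algom-Kfir–Bestvina [1] explained the Handel–Mosher theorem by an inequality of the form
$$d(Y,X)\le A\,d(X,Y)+\Psi(Y)-\Psi(X)\tag{1.1}$$
on Outer space. Their function $\Psi$ is a sum over the mod 2 homology classes of all double covers, and their constant $A$ is exponential in $n$. From this work, [14] deduces that $\beta_n$ is polynomially bounded. That paper also gives lower bounds of order $N^{n-1}$ for $\beta_n$ and $N^n$ for $\alpha_n$, and it settles rank two.

In this paper we find the best constant in (1.1) in every rank. We also determine the exponents in the Problem to within a factor of $3/2$.

We first fix some terminology. A *marked graph* is a finite connected graph with all valences at least three, together with an identification of its fundamental group with $F_n$ up to conjugation. A *metric graph* $X$ is a marked graph with positive edge lengths. Let $\ell_X(\gamma)$ be the length of the immersed loop representing $\gamma$, and put
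$$L(X,Y)=\sup_\gamma \frac{\ell_Y(\gamma)}{\ell_X(\gamma)}.$$
*Outer space* [5] consists of the metric graphs of total length one, and its *Lipschitz metric* is $d=\log L$ (see [8]). Throughout,
$$m=3n-3$$
is the number of edges of a trivalent marked graph.

**Definition 1.1.** Let $\Gamma$ be a trivalent marked graph with edge set $E$. To a vector $c\in\mathbb R^E$ and a vertex we associate the three coordinates of $c$ on the edges at that vertex, a loop being counted twice. Let $K_\Gamma$ be the cone of vectors for which every such triple satisfies the triangle inequalities. Let $\mathcal L_\Gamma$ be the lattice of integer vectors for which every such triple has even sum. The elements of $K_\Gamma\cap\mathcal L_\Gamma$ are called *admissible*. Volume in $\mathbb R^E$ is normalized so that $\mathcal L_\Gamma$ has covolume one.

The *weight* $c(\gamma)\in\mathbb Z^E$ of a cyclic word records how often its immersed loop in $\Gamma$ crosses each edge, in either direction. Every metric graph $X$ is obtained by collapsing a forest in some trivalent marked graph $\Gamma$, which we call a *resolution* of $X$. Giving length zero to the edges of this forest, we get a vector $\ell\in\mathbb R^E$ with nonnegative entries such that $\ell_X(\gamma)=\langle\ell,c(\gamma)\rangle$.

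**Definition 1.2.** Put $P_X=\{c\in K_\Gamma:\langle\ell,c\rangle\le1\}$ and $V(X)=\operatorname{vol}P_X$.

Lemma 2.3 will show that $V(X)$ is finite, positive and independent of the resolution. It does not depend on the marking, and multiplying all lengths by $r$ multiplies it by $r^{-m}$.

For example, a theta graph with edge lengths $a,b,s$ has $V^{-1}=6(a+b)(a+s)(b+s)$. Two loops of lengths $a,b$ joined by an edge of length $s$ have $V^{-1}=6ab(a+b+2s)$. At $s=0$ these are two resolutions of the same rose, and the two values agree.

Our results are the following. They are proved in Sections 3 and 4.

**Theorem 1.3.** *(i) Any two metric graphs $X,Y$ satisfy*
$$L(Y,X)\le L(X,Y)^{3n-4}\,\frac{V(Y)}{V(X)}.$$
*Thus (1.1) holds with $A=3n-4$ and $\Psi=\log V$.*

*(ii) If (1.1) holds for all $X,Y$ in Outer space, with any real-valued function $\Psi$, then $A\ge3n-4$.*

**Theorem 1.4.** *(i) Every $\phi\in\operatorname{Out}F_n$ satisfies*
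$$\Lambda(\phi^{-1})\le\Lambda(\phi)^{3n-4},\qquad\lambda(\phi^{-1})\le\lambda(\phi)^{3n-4}.$$

*(ii) For $n\ge3$ there is $\varepsilon_n>0$ such that, for all large $N$,*
$$\varepsilon_nN^{2n-2}\le\beta_n(N)\le2nN^{3n-4},\qquad \varepsilon_nN^{2n-1}\le\alpha_n(N)\le2n(n+1)N^{3n-3}.$$

*(iii) For $n\ge3$, the supremum of $\log\lambda(\phi^{-1})/\log\lambda(\phi)$ over the fully irreducible $\phi\in\operatorname{Out}F_n$ lies between $2n-2$ and $3n-4$.*

In particular the optimal Handel–Mosher constant is of linear order in the rank, and the exponent $n-1$ of Cramer's rule fails in every rank $n\ge3$. The method also gives a form of Hadamard's inequality that holds along a whole automorphic orbit.

**Corollary 1.5.** *Fix a trivalent marked graph $\Gamma$. There is a constant $C$ such that all cyclic words $u_1,\dots,u_m$ and all $\phi\in\operatorname{Out}F_n$ satisfy*
$$|\det(c(u_1),\dots,c(u_m))|\le C\,|\phi(u_1)|\cdots|\phi(u_m)|.$$
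*If the determinant is nonzero and all $u_i$ and $\phi(u_i)$ have length at most $N$, then $\Lambda(\phi^{-1})\le CN^{3n-3}$.*

The main idea is to count one vector space in two ways. Consider the products of $\operatorname{SL}_2(\mathbb C)$-traces of loops whose total length in $Y$ is at most $t$. They span a space of dimension asymptotic to $V(Y)t^m$. On the other hand, products with different weights in a resolution of $X$ are linearly independent. A loop that is short in $Y$ and very long in $X$ would therefore produce too many independent functions.

Several ingredients are known. The model for the argument is Gabber's inequality $\deg f^{-1}\le(\deg f)^{k-1}$ for polynomial automorphisms of $\mathbb C^k$ (see [3]). Hadari [10] related degree growth on character varieties to word growth. Counting leading terms by the volume of a convex body is the method of Newton–Okounkov bodies [13]. Admissible weights index the spin network basis [2], their polytopes appear in [12], and the leading term of a trace is familiar from shear coordinates [7]. The closest earlier construction is that of Manon [16], who associated valuations and toric degenerations of the character variety with points of Outer space. Section 2 reproves the part of this material that we need. The new steps are the comparison of two points of Outer space in Section 3, the proof of optimality, and the examples in Section 4.

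## 2. Preliminaries

A *family* is a finite list $\mu=(\gamma_1,\dots,\gamma_k)$ of cyclic words, possibly empty and possibly with repetitions. Its weight $c(\mu)$ and length $\ell_X(\mu)$ are the sums of those of its members. Its *trace function* is
$$\tau_\mu:\operatorname{Hom}(F_n,\operatorname{SL}_2(\mathbb C))\to\mathbb C,\qquad \tau_\mu(\rho)=\prod_i\operatorname{tr}\rho(\gamma_i).$$
This function does not depend on any choice of graph. For a metric graph $X$, let $\mathcal T_X(t)$ be the linear span of the $\tau_\mu$ with $\ell_X(\mu)\le t$.

In the first two lemmas, $\Gamma$ is any trivalent marked graph.

**Lemma 2.1.** *The weights of families are exactly the admissible vectors.*

*Proof.* Consider a vertex with half-edges $h_1,h_2,h_3$, on which a vector takes the values $c_1,c_2,c_3$. If the vector is the weight of a family, then $(c_i+c_j-c_k)/2$ is the number of passages between $h_i$ and $h_j$, where $\{i,j,k\}=\{1,2,3\}$. These three numbers are nonnegative integers, which is the condition of admissibility.

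Conversely, let $c$ be admissible. Draw $c_e$ strands along each edge $e$. At each vertex, join $(c_i+c_j-c_k)/2$ strands of $h_i$ to strands of $h_j$, for each of the three pairs. This uses every end once and gives a family of immersed loops of weight $c$. $\square$

**Lemma 2.2.** *Families with pairwise distinct weights have linearly independent trace functions.*

*Proof.* For each half-edge $h$ choose $g_h\in\operatorname{SL}_2(\mathbb C)$ so that, at every vertex, the first columns of the three matrices are pairwise independent. For each edge $e$ take a variable $z_e\in\mathbb C^*$ and put
$$J_e=\begin{pmatrix}0&z_e\\-z_e^{-1}&0\end{pmatrix}.$$
Orient $e$ from its half-edge $h$ to its half-edge $h'$, and assign to it the matrix $g_hJ_eg_{h'}^{-1}$. The reversed edge receives the inverse matrix, which is $-g_{h'}J_eg_h^{-1}$. Multiplying along loops gives a representation of $F_n$ depending on the $z_e$.

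The trace of an immersed loop $\gamma=e_1\cdots e_k$ is
$$\pm\operatorname{tr}(J_{e_1}M_1\cdots J_{e_k}M_k),$$
where each $M_i$ has the form $g_h^{-1}g_{h'}$ for two *distinct* half-edges at one vertex. The lower left entry $(M_i)_{21}$ is the determinant of the first columns of $g_h$ and $g_{h'}$, so it is nonzero.

Expand the trace as a Laurent polynomial in the $z_e$. Choosing the entry $z_{e_i}$ in every factor gives the term $\pm\prod_i(M_i)_{21}\,z^{c(\gamma)}$. Every other choice gives an exponent vector that is strictly smaller than $c(\gamma)$ in the coordinatewise order.

It follows that each $\tau_\mu$ specializes to a nonzero multiple of $z^{c(\mu)}$ plus smaller monomials. In a nontrivial linear combination of trace functions with distinct weights, choose a maximal weight among those that occur. Its monomial appears in only one summand, so the combination is not zero. $\square$

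We shall use the fact that a bounded convex set $Q\subset\mathbb R^E$ satisfies
$$\#(tQ\cap\mathcal L_\Gamma)=\operatorname{vol}(Q)\,t^m+o(t^m)\qquad(t\to\infty).\tag{2.1}$$

**Lemma 2.3.** *For any resolution $\Gamma$ of a metric graph $X$, the set $P_X$ is a bounded polytope with nonempty interior, and*
$$\dim\mathcal T_X(t)=\#(tP_X\cap\mathcal L_\Gamma).$$
*Hence $V(X)=\lim_{t\to\infty}t^{-m}\dim\mathcal T_X(t)$, which does not depend on $\Gamma$.*

*Proof.* The cone $K_\Gamma$ is rational and polyhedral, lies in the nonnegative orthant, and has $(1,\dots,1)$ in its interior. Each extreme ray contains a nonzero admissible vector. By Lemma 2.1 this is the weight of a nonempty family, so $\langle\ell,\cdot\rangle$ is positive on it. This proves the first assertion. Lemmas 2.1 and 2.2 give $\dim\mathcal T_X(t)\ge\#(tP_X\cap\mathcal L_\Gamma)$.

For the opposite inequality, write $G=\operatorname{SL}_2(\mathbb C)$ and $W_j=\operatorname{Sym}^j\mathbb C^2$. Each $W_j$ is self-dual. We use two standard facts.

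* (Peter–Weyl) The ring of polynomial functions on $G$ is $\bigoplus_{j\ge0}W_j^*\otimes W_j$ as a $G\times G$-module. Polynomials of degree at most $k$ in the matrix entries lie in the summands with $j\le k$.
* (Clebsch–Gordan) The space of $G$-invariants in $W_a\otimes W_b\otimes W_c$ has dimension one if $a,b,c$ satisfy the triangle inequalities and have even sum. Otherwise it is zero.

Orient the edges of $\Gamma$. A point of $G^E$ defines a representation of $F_n$ up to conjugacy, and every representation arises in this way. So we may regard $\mathcal T_X(t)$ as a space of polynomial functions on $G^E$. These functions are invariant under one copy of $G$ for each vertex, acting on the matrices of the incident edges by change of basis.

Inversion in $G$ is linear in the matrix entries. Hence $\tau_\mu$ has degree at most $c_e(\mu)$ in the matrix of the edge $e$. It therefore lies in the sum of the spaces
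$$\bigotimes_{e\in E}W_{j_e}^*\otimes W_{j_e}\qquad\text{with }0\le j_e\le c_e(\mu)\text{ for all }e.$$
Since $\ell$ has nonnegative entries, these indices satisfy $\langle\ell,j\rangle\le\ell_X(\mu)$. Now group the tensor factors by vertices. The invariants in the space indexed by $j$ have dimension one if $j$ is admissible, and dimension zero otherwise. So $\dim\mathcal T_X(t)$ is at most the number of admissible $j$ with $\langle\ell,j\rangle\le t$.

The last assertion follows from (2.1). $\square$

## 3. Proof of Theorem 1.3

The following lemma compares weights in one graph with lengths in another. No relation between the two markings is assumed.

**Lemma 3.1.** *Let $\Gamma$ be a trivalent marked graph and $Y$ a metric graph. Let $\gamma_1,\dots,\gamma_k$ be cyclic words, and let $\Delta$ be the convex hull of $0$ and the points $c(\gamma_i)/\ell_Y(\gamma_i)$, with weights taken in $\Gamma$. Then $\operatorname{vol}\Delta\le V(Y)$.*

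*Proof.* Let $c\in t\Delta\cap\mathcal L_\Gamma$. Then $c=\sum_is_ic(\gamma_i)$ with $s_i\ge0$ and $\sum_is_i\ell_Y(\gamma_i)\le t$. The vector
$$c'=c-\sum_i\lfloor s_i\rfloor\,c(\gamma_i)=\sum_i(s_i-\lfloor s_i\rfloor)\,c(\gamma_i)$$
lies in $\mathcal L_\Gamma$ by the first expression and in $K_\Gamma$ by the second. The second also shows that $c'$ belongs to a finite set independent of $t$. By Lemma 2.1, each vector of that finite set is the weight of a family. Fix such families, and let $t_0$ bound their lengths in $Y$.

Adding $\lfloor s_i\rfloor$ copies of each $\gamma_i$ to the family for $c'$, we obtain a family of weight $c$ whose length in $Y$ is at most $t+t_0$. Lemma 2.2 now gives
$$\#(t\Delta\cap\mathcal L_\Gamma)\le\dim\mathcal T_Y(t+t_0).$$
Divide by $t^m$ and let $t\to\infty$, using (2.1) and Lemma 2.3. $\square$

**Lemma 3.2.** *If $L(X,Y)\le1$, then $L(Y,X)\le V(Y)/V(X)$.*

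*Proof.* Let $\Gamma$ be a resolution of $X$ with length vector $\ell$. Each nonzero vertex of $P_X$ has the form $c(\mu)/\ell_X(\mu)$ for some family $\mu$, and
$$\frac{c(\mu)}{\ell_X(\mu)}=\sum_{\delta\in\mu}\frac{\ell_Y(\delta)}{\ell_X(\mu)}\cdot\frac{c(\delta)}{\ell_Y(\delta)}.$$
The coefficients are nonnegative, and their sum is at most one because $\ell_Y\le\ell_X$.

Fix a cyclic word $\gamma$. Apply Lemma 3.1 to $\gamma$ together with the members of these finitely many families. The resulting set $\Delta$ contains $P_X$ and the point $p=c(\gamma)/\ell_Y(\gamma)$. Put
$$r=\langle\ell,p\rangle=\ell_X(\gamma)/\ell_Y(\gamma)\ge1.$$

The polytope $P_X$ is the pyramid with apex $0$ over the face $B=\{c\in K_\Gamma:\langle\ell,c\rangle=1\}$. The pyramid with apex $p$ over $B$ lies on the other side of the hyperplane containing $B$, and its height is $r-1$ times that of $P_X$. Both pyramids are contained in $\Delta$. Hence
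$$r\,V(X)=V(X)+(r-1)V(X)\le\operatorname{vol}\Delta\le V(Y).$$
Taking the supremum over $\gamma$ completes the proof. $\square$

**Proof of Theorem 1.3.** (i) Put $r=L(X,Y)$, and let $Y'$ be $Y$ with all lengths divided by $r$. Then $L(X,Y')=1$, $L(Y',X)=rL(Y,X)$ and $V(Y')=r^mV(Y)$. Lemma 3.2 gives $L(Y,X)\le r^{m-1}V(Y)/V(X)$, and $m-1=3n-4$.

(ii) We construct a closed chain of points that is almost $m-1$ times longer in one direction than in the other.

Take a path from a vertex $p_1$ to a vertex $p_2$, with interior vertices $q_3,\dots,q_n$ in this order. For $j\ge3$, join $q_j$ by an edge to a new vertex $p_j$. Attach a loop at each of $p_1,\dots,p_n$. The result is a trivalent graph of rank $n$, and we fix a marking on it.

Given edge lengths, let $a_i$ be the length of the loop at $p_i$. For $i\ne j$ put
$$b_{ij}=a_i+a_j+2\operatorname{dist}(p_i,p_j).$$
This is the length of an immersed loop going once around each of the loops at $p_i$ and $p_j$. Directly from the definition,
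$$b_{jk}=b_{2j}+b_{1k}-b_{12}\qquad(3\le j<k\le n).\tag{3.1}$$

**Claim.** *The length of any immersed loop is a nonnegative linear combination of the $a_i$ and $b_{ij}$, with coefficients independent of the edge lengths.*

*Proof of the Claim.* This is clear for a power of one of the $n$ loops. Any other immersed loop visits vertices $p_{i_1},\dots,p_{i_k}$ in cyclic order, with consecutive ones distinct. It winds $w_s\ge1$ times around the loop at $p_{i_s}$, and travels between these vertices along geodesics of the tree. Its length is $\sum_s(w_s-1)a_{i_s}+\frac12\sum_sb_{i_si_{s+1}}$. $\square$

The $m$ numbers
$$b_{12};\qquad a_1,\dots,a_n;\qquad b_{1j},\ b_{2j}\quad(3\le j\le n)$$
determine the distances from $p_1$ and $p_2$ to every $p_j$, and hence all edge lengths. So they are linear coordinates on the space of edge lengths. We list them with $b_{12}$ first.

Let $X_0$ have the edges $q_jp_j$ of length $M$ and all other edges of length one. Then $b_{12}=2n$, and $b_{jk}\ge4M$ for $3\le j<k$. Let $r>1$, and obtain $X_i$ from $X_{i-1}$ by dividing the $i$-th coordinate by $r$. If $r$ is close enough to $1$, all edge lengths remain positive. The graph $X_m$ is $X_0$ scaled by $1/r$.

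Each coordinate is the length of a loop, so $L(X_i,X_{i-1})\ge r$ for all $i$. For $i\ge2$, equation (3.1) and the Claim give $L(X_{i-1},X_i)\le1$. In the first step, the only quantities among the $a_i$ and $b_{ij}$ that increase are the $b_{jk}$ with $3\le j<k$. They increase by $2n(1-1/r)\le2n\log r$, so that
$$\log L(X_0,X_1)\le\frac{n}{2M}\log r.$$

Let $\bar X_i$ be $X_i$ rescaled to total length one. Then $\bar X_m=\bar X_0$. When distances are summed along the chain, the rescaling factors telescope, and we get
$$\sum_{i=1}^md(\bar X_{i-1},\bar X_i)\le\Big(1+\frac n{2M}\Big)\log r,\qquad\sum_{i=1}^md(\bar X_i,\bar X_{i-1})\ge(m-1)\log r.$$
Now sum (1.1) around the chain. The terms involving $\Psi$ cancel, so the second sum is at most $A$ times the first. Both sums are nonnegative and the second is positive, so $A\ge(m-1)/(1+n/(2M))$. Letting $M\to\infty$ proves (ii). $\square$

For $\phi\in\operatorname{Out}F_n$, let $R_\phi$ be the rose with unit edge lengths, marked so that $\ell_{R_\phi}(\gamma)=|\phi(\gamma)|$. The number $V(R_\phi)$ depends only on $n$.

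**Proof of Corollary 1.5.** Apply Lemma 3.1 to $u_1,\dots,u_m$ with $Y=R_\phi$. The set $\Delta$ is a simplex, and its volume is a fixed multiple of $|\det(c(u_1),\dots,c(u_m))|/\prod_i|\phi(u_i)|$. This gives the first assertion.

Suppose the determinant is nonzero. It is an integer, so its absolute value is at least one. For any cyclic word $\gamma$, write $c(\gamma)=\sum_it_ic(u_i)$. Cramer's rule and the first assertion, with $\gamma$ in place of $u_i$, give $|t_i|\le C|\phi(\gamma)|N^{m-1}$. For every cyclic word, the sum of the coordinates of its weight is comparable to its length, with constants depending only on $\Gamma$. After enlarging $C$ we therefore have $|\gamma|\le CN^m|\phi(\gamma)|$. $\square$

## 4. Proof of Theorem 1.4

The upper bounds follow from Theorem 1.3 once the various norms have been compared. This is done in Lemmas 4.1 and 4.2, which are elementary. Lemma 4.3 constructs the examples, and Lemma 4.4 is used to make them fully irreducible.

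**Lemma 4.1.** *For each $\phi\in\operatorname{Out}F_n$ there is a cyclic word $\gamma$ with $|\gamma|\le2$ and $\|\phi\|\le n|\phi(\gamma)|$. Consequently $\Lambda(\phi)\le\|\phi\|\le2n\Lambda(\phi)$.*

*Proof.* Choose a representative $\Phi$ of least norm and put $w_i=\Phi(x_i)$. For a letter $a$, let $k$ be the number of the $2n$ words $w_i^{\pm1}$ that begin with $a$. Replacing every $w_i$ by $a^{-1}w_ia$ changes the norm by $2n-2k$. Hence $k\le n$.

Let $w_i$ be a longest of the words. If it is cyclically reduced, take $\gamma=x_i$. Otherwise $w_i$ and $w_i^{-1}$ begin with the same letter $a$. At most $n-2$ of the other words begin with $a$, so there is $j$ for which neither $w_j$ nor $w_j^{-1}$ does. Then $w_iw_j$ is cyclically reduced as written, and we take $\gamma=x_ix_j$. In both cases $|\phi(\gamma)|\ge|w_i|\ge\|\phi\|/n$. The inequality $\Lambda(\phi)\le\|\phi\|$ is clear. $\square$

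**Lemma 4.2.** *For all integers $N\ge n$,*
$$\alpha_n(N)\le(n+1)N\beta_n(N)\qquad\text{and}\qquad\alpha_n((4n+1)N)\ge\frac{N\beta_n(N)}{2n}.$$

*Proof.* Let $\|\Phi\|\le N$, and let $\Theta$ be a representative of least norm of the inverse outer class. Then $\Theta\Phi$ is conjugation by some word $h$. For a generator $x_i$ such that $h$ does not end in $x_i^{\pm1}$, the word $hx_ih^{-1}$ is reduced. Thus $2|h|\le\|\Theta\Phi\|\le N\|\Theta\|$. Since $\Phi^{-1}(x)=h^{-1}\Theta(x)h$, we get
$$\|\Phi^{-1}\|\le\|\Theta\|+2n|h|\le(n+1)N\beta_n(N).$$

For the second inequality, choose $\Phi$ with $\|\Phi\|\le N$ whose outer class satisfies $\|\phi^{-1}\|=\beta_n(N)$. Apply Lemma 4.1 to $\phi^{-1}$, and let $g$ be a word of length at most two representing the resulting cyclic word. Put
$$\Phi'(x)=g^N\Phi(x)g^{-N},\qquad h=\Phi^{-1}(g)^N.$$
Then $\|\Phi'\|\le(4n+1)N$, $|h|\ge N\beta_n(N)/n$, and $\Phi'^{-1}(x)=h^{-1}\Phi^{-1}(x)h$.

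Let $M=\alpha_n((4n+1)N)$ and $w_i=\Phi^{-1}(x_i)$. In the Cayley tree, $w_1$ and $w_2$ move both of the vertices $1$ and $h$ by at most $M$. So both vertices lie within $M/2$ of both axes, and the two axes overlap in a segment of length at least $|h|-M$. Since $w_1$ and $w_2$ do not commute, the overlap is shorter than the sum of their translation lengths, which is at most $M$. Hence $|h|\le2M$. $\square$

From now on $n\ge3$. Occurrences of a word in a cyclic word are read cyclically; for instance, $aba$ occurs once in the cyclic word $ab$. Let $\nu(\gamma)$ be the number of occurrences of $(x_nx_{n-1}x_n)^{\pm1}$ in $\gamma$.

**Lemma 4.3.** *For each $N\ge2$ there is an automorphism $\Phi_N$, with outer class $\phi_N$, having the following properties.*

*(i) $\|\Phi_N\|\le22nN$.*

*(ii) For every $\gamma$, the cyclic word $\phi_N^{-1}(\gamma)$ contains at least $(N-1)^{2n-3}\nu(\gamma)$ disjoint occurrences of $x_n^{\pm N}$.*

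*(iii) Modulo $N$, the action of $\Phi_N$ on the abelianization is given by a permutation matrix $P$ that is independent of $N$ and satisfies $P[x_n]=[x_2]$.*

*Proof.* For $3\le j\le n$ put
$$u_j=(x_{j-2}x_{j-1})^N,\qquad y_j=u_j^{-1}x_ju_j,$$
and then put $y_2=y_3^{-N}x_2y_3^N$ and $y_1=x_1$. Let $(t_1,\dots,t_n)=(y_3,\dots,y_n,y_1,y_2)$, and define
$$z_i=t_it_{i+1}^N\quad(i<n),\qquad z_n=t_n.$$

Starting from the basis $x_1,\dots,x_n$, replace $x_j$ by $y_j$ for $j=n,n-1,\dots,2$. Then replace $t_i$ by $z_i$ for $i=1,\dots,n-1$. Each step multiplies one element of the current basis on the left and right by words in the others. So $z_1,\dots,z_n$ is a basis, and we define $\Phi_N(x_i)=z_i$.

Every power $y_j^k$ has length at most $10N+|k|$. Hence $|z_i|\le22N$, which proves (i). Part (iii) is immediate from the formulas.

For (ii), note that $\phi_N^{-1}(\gamma)$ is the expression of $\gamma$ in the basis $z_1,\dots,z_n$, with $z_i$ renamed $x_i$. We follow this expression through the replacements.

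Suppose a step replaces a letter $a$ by $a'$, where $a=ga'h$ and $g,h$ are words in the other letters. Consider two cyclically consecutive occurrences of $a^{\pm1}$. If their signs are opposite, the nontrivial word between them is replaced by a conjugate of itself, so no letters $a'^{\pm1}$ cancel. If they form a subword $awa$, the word between them becomes the reduced form of $hwg$. Different consecutive pairs give disjoint subwords. This has the following consequences, together with the corresponding ones for the inverse words.

*Replacing $x_j$ by $y_j$, for $j\ge3$.* An occurrence of $x_jx_{j-1}x_j$ produces the reduced word
$$u_j^{-1}x_{j-1}u_j=(x_{j-1}^{-1}x_{j-2}^{-1})^N\,x_{j-1}(x_{j-2}x_{j-1})^N.$$
This contains $N$ occurrences of $x_{j-1}x_{j-2}x_{j-1}$.

*Replacing $x_2$ by $y_2$.* An occurrence of $x_2x_1x_2$ produces $y_3^{-N}x_1y_3^N$. This contains at least $N-1$ occurrences of $y_3^{\pm2}=t_1^{\pm2}$.

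*Replacing $t_i$ by $z_i$.* An occurrence of $t_i^2$ produces $t_{i+1}^{-N}$. This contains $N-1$ occurrences of $t_{i+1}^{-2}$.

There are $2n-2$ steps in all. After the first $2n-3$ of them we have at least $(N-1)^{2n-3}\nu(\gamma)$ occurrences of $t_{n-1}^{\pm2}$. In the last step these produce disjoint occurrences of $z_n^{\mp N}$. $\square$

The next lemma is a version of the familiar homological test for irreducibility (cf. [9]).

**Lemma 4.4.** *Let $p$ be a prime that is sufficiently large in terms of $n$. Let $\zeta$ generate the group of elements of norm one in $\mathbb F_{p^n}^*$. Then $\zeta$ has degree $n$ over $\mathbb F_p$. If the matrix of $\phi\in\operatorname{Out}F_n$ on the abelianization is conjugate modulo $p$ to multiplication by $\zeta$, then $\phi$ is fully irreducible.*

*Proof.* Take $p$ greater than the order of every root of unity of degree at most $n^2$ over $\mathbb Q$. The order of $\zeta$ is $(p^n-1)/(p-1)>p^{n-1}$. For $1\le k\le p$ and $1\le i\le n/2$ we have $i\le n-2$, and so $0<k(p^i-1)<p^{n-1}$. Thus $\zeta^{kp^i}\ne\zeta^k$. It follows that $\zeta^k$ has $n$ distinct conjugates for every $1\le k\le p$.

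Let $M$ be the integer matrix of $\phi$. Its characteristic polynomial is irreducible modulo $p$, hence irreducible over $\mathbb Q$. Suppose that a positive power of $\phi$ preserves the conjugacy class of a nontrivial proper free factor. Then the same power of $M$ has reducible characteristic polynomial, so two distinct eigenvalues of $M$ have a common power.

Their quotient is a root of unity of degree at most $n^2$. Its order $k$ is therefore less than $p$. The matrix $M^k$ has a repeated eigenvalue, so the discriminant of its characteristic polynomial vanishes, and it also vanishes modulo $p$. This contradicts the first paragraph. $\square$

**Proof of Theorem 1.4.** (i) We have $L(R_1,R_\phi)=\Lambda(\phi)$, $L(R_\phi,R_1)=\Lambda(\phi^{-1})$ and $V(R_\phi)=V(R_1)$. So Theorem 1.3 (i) gives the first inequality. Applying it to $\phi^k$ and taking $k$-th roots gives the second.

(ii) By (i) and Lemma 4.1,
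$$\|\phi^{-1}\|\le2n\Lambda(\phi^{-1})\le2n\|\phi\|^{3n-4}.$$
Since $\nu(x_nx_{n-1})=1$, Lemma 4.3 gives
$$\beta_n(22nN)\ge\Lambda(\phi_N^{-1})\ge\tfrac12N(N-1)^{2n-3}.$$
As $\beta_n$ is nondecreasing, this proves the bounds for $\beta_n$. Those for $\alpha_n$ follow from Lemma 4.2.

(iii) The upper bound follows from (i). For the lower bound, fix $p$ and $\zeta$ as in Lemma 4.4, and let $P$ be as in Lemma 4.3.

**Claim.** *There is $\Theta\in\operatorname{Aut}F_n$ with $\Theta(x_n)=x_nx_{n-1}$ whose matrix modulo $p$ is $SP$, where $S$ is conjugate to multiplication by $\zeta$.*

*Proof of the Claim.* The vectors $[x_2]$ and $[x_n]+[x_{n-1}]$ are independent. Extend them to a basis of $\mathbb F_p^n$, identify this basis with $1,\zeta,\dots,\zeta^{n-1}$, and let $S$ be multiplication by $\zeta$. Then $\det S=1$ and $SP[x_n]=[x_n]+[x_{n-1}]$.

Let $\Sigma$ send $x_n$ to $x_nx_{n-1}$ and fix the other generators, and let $\bar\Sigma$ be its matrix. Then $\bar\Sigma^{-1}SP$ fixes $[x_n]$ and has determinant $\pm1$. The group of matrices over $\mathbb F_p$ with these two properties is generated by the matrices of $x_1\mapsto x_1^{-1}$ and of $x_i\mapsto x_ix_j$, where $i\ne n$ and $j\neq i$. All these automorphisms fix $x_n$. Composing $\Sigma$ with a suitable product of them gives $\Theta$. $\square$

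Let $\theta$ be the outer class of $\Theta$. For $N$ divisible by $p$, put $\chi_N=\theta\phi_N^{-1}$. Its matrix modulo $p$ is $S$, so it is fully irreducible by Lemma 4.4.

We now use the bounded cancellation lemma [4]. It gives a constant $B$, depending only on $\Theta$, such that the reduced image of any subword of a reduced or cyclic word survives in the reduced image of the whole word, except for at most $B$ letters at each end. Disjoint subwords leave disjoint survivors.

We have $\Theta(x_n^N)=(x_nx_{n-1})^N$. Hence each occurrence of $x_n^{\pm N}$ in Lemma 4.3 (ii) contributes at least $N-B-2$ to $\nu(\chi_N(\gamma))$. Therefore
$$\nu(\chi_N(\gamma))\ge(N-1)^{2n-3}(N-B-2)\,\nu(\gamma)$$
for every $\gamma$. Iterating from $\gamma=x_nx_{n-1}$, and using that the length of a cyclic word is at least its value of $\nu$, we obtain for large $N$
$$\lambda(\chi_N)\ge(N-1)^{2n-3}(N-B-2).$$
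On the other hand,
$$1<\lambda(\chi_N^{-1})\le\Lambda(\phi_N)\Lambda(\theta^{-1})\le22n\,\Lambda(\theta^{-1})\,N,$$
where the first inequality follows from (i). So the lower limit of $\log\lambda(\chi_N)/\log\lambda(\chi_N^{-1})$ is at least $2n-2$. Taking $\phi=\chi_N^{-1}$ proves (iii). $\square$

## 5. Limitations

Theorem 1.3 determines the asymmetry constant of Outer space exactly, but Theorem 1.4 does not determine the exact exponent for automorphisms. For $n\ge3$ that exponent lies between $2n-2$ and $3n-4$; in rank three it lies between $4$ and $5$.

The reason for the gap can be seen in the proof of Theorem 1.3 (ii). The chain used there is very short, and each of its $m$ steps shrinks a different loop. An automorphism with exponent close to $3n-4$ would require a long path along which one loop shrinks at nearly the maximal rate throughout. In rank two this is impossible, since the constant of Theorem 1.3 is $2$ while $\beta_2(N)=N$ by [14]. We expect $2n-2$ to be the true exponent for $n\ge3$, but we have no proof. Theorem 1.3 (ii) shows that it cannot be obtained by a better choice of $\Psi$ in (1.1).

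Finally, Corollary 1.5 needs $3n-3$ words with independent weights. It gives no bound on the size of an automorphism carrying a single word to another, and it does not address the counting problem of [15, 17].

## References

1. Y. Algom-Kfir and M. Bestvina, Asymmetry of Outer space, *Geom. Dedicata* **156** (2012), 81–92.
2. J. C. Baez, Spin networks in gauge theory, *Adv. Math.* **117** (1996), 253–272.
3. H. Bass, E. H. Connell and D. Wright, The Jacobian conjecture: reduction of degree and formal expansion of the inverse, *Bull. Amer. Math. Soc.* **7** (1982), 287–330.
4. D. Cooper, Automorphisms of free groups have finitely generated fixed point sets, *J. Algebra* **111** (1987), 453–456.
5. M. Culler and K. Vogtmann, Moduli of graphs and automorphisms of free groups, *Invent. Math.* **84** (1986), 91–119.
6. S. Dowdall, I. Kapovich and C. J. Leininger, Unbounded asymmetry of stretch factors, *C. R. Math. Acad. Sci. Paris* **352** (2014), 885–887.
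7. V. V. Fock, Dual Teichmüller spaces, arXiv:dg-ga/9702018.
8. S. Francaviglia and A. Martino, Metric properties of Outer space, *Publ. Mat.* **55** (2011), 433–473.
9. S. M. Gersten and J. R. Stallings, Irreducible outer automorphisms of a free group, *Proc. Amer. Math. Soc.* **111** (1991), 309–314.
10. A. Hadari, Algebraic entropy and the action of mapping class groups on character varieties, *Adv. Math.* **226** (2011), 3282–3296.
11. M. Handel and L. Mosher, The expansion factors of an outer automorphism and its inverse, *Trans. Amer. Math. Soc.* **359** (2007), 3185–3208.
12. L. C. Jeffrey and J. Weitsman, Bohr–Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula, *Comm. Math. Phys.* **150** (1992), 593–630.
13. K. Kaveh and A. G. Khovanskii, Newton–Okounkov bodies, semigroups of integral points, graded algebras and intersection theory, *Ann. of Math.* **176** (2012), 925–978.
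14. M. Ladra, P. V. Silva and E. Ventura, Bounding the gap between a free group (outer) automorphism and its inverse, *Collect. Math.* **67** (2016), 329–346; arXiv:1212.6749.
15. D. Lee, Counting words of minimum length in an automorphic orbit, *J. Algebra* **301** (2006), 35–58.
16. C. Manon, Toric geometry of $\operatorname{SL}_2(\mathbb C)$ free group character varieties from Outer space, *Canad. J. Math.* **70** (2018), 354–399.
17. A. G. Myasnikov and V. Shpilrain, Automorphic orbits in free groups, *J. Algebra* **269** (2003), 18–27.
18. J. H. C. Whitehead, On equivalent sets of elements in a free group, *Ann. of Math.* **37** (1936), 782–800.
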